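# Directed Diameter Has a Fixed Superlinear Barrier at Every Ratio Below 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dalirrooyfard and Wein, and independently Li, proved that a $(2-1/k-\delta)$-approximation of the diameter of an $m$-edge digraph conditionally requires time $m^{1+1/(k-1)-o(1)}$. This exponent tends to 1 as the ratio tends to 2. We prove lower bounds that do not decay. Every ratio below 2 requires time $m^{46/43-o(1)}$ in weighted digraphs, under a hypothesis on branching programs that follows from the $k$-OV Hypothesis. Every ratio below 2 requires time $m^{6/5-o(1)}$ in unweighted digraphs, under the All-Nodes Cycle Hypothesis. We also derive the original trade-off, for unweighted digraphs, from the branching-program hypothesis. None of these results assumes SETH.

## 1. Introduction

An $\alpha$-approximation of the diameter returns a value between $\mathrm{diam}(G)/\alpha$ and $\mathrm{diam}(G)$. Two shortest-path computations give a 2-approximation in near-linear time.

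### 1.1 Best previous results

The best lower bound we know of is the following conditional trade-off.

> **(★)** For every integer $k\ge2$ and every $\delta>0$, a $(2-1/k-\delta)$-approximation requires time $m^{k/(k-1)-o(1)}$.

The cases $k=2,3,4$ originate in [RV13], [BRSVW18] and [Bon21a], the last two for weighted graphs. Dalirrooyfard and Wein [DW21] and Li [Li21] proved (★) for all $k$ in unweighted digraphs. Bonnet [Bon21b] (for $k=4$) and Dalirrooyfard, Li and Vassilevska Williams [DLV21] (for all $k$) extended it to unweighted undirected graphs. It remains the benchmark in recent work [KRQV26], and we know of no stronger bound even for weighted digraphs.

These results were stated under SETH, whose refutation was announced in October 2026 [Ope26, Cla26]. The reductions start from $k$-Orthogonal Vectors ($k$-OV), whose hardness is still open (see [Chu26]).

On the algorithmic side, ratio $3/2$ is achievable in time $\tilde O(m^{3/2})$ [RV13, CLRSTV14]. In unweighted undirected graphs, ratio $2-2^{-j}$ with constant additive error is achievable in time $\tilde O(m^{1+1/(j+1)})$ [CGR16]. In digraphs, Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23] achieve ratios below 2 with exponents between $1.4$ and $1.46$. They ask whether directed diameter is truly harder than undirected diameter.

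### 1.2 Hypotheses

**$k$-OV Hypothesis** (as in [DW21]). For every $k\ge2$ there is $c_k$ such that the following problem requires time $N^{k-o(1)}$: given $N$ vectors in $\{0,1\}^{c_k\log N}$, decide whether some $k$ of them have coordinatewise product zero.

A *branching program* is a DAG with a start node and two sinks, accept and reject. Each other node queries one Boolean variable and has one successor for each answer. Its size is its number of nodes.

**BP Hypothesis.** There is no $\eta>0$ such that satisfiability of branching programs with $n$ variables and size at most $2^{\eta n}$ can be decided in time $O(2^{(1-\eta)n})$.

Hypotheses of this kind were introduced by Abboud, Hansen, Vassilevska Williams and Williams [AHVW16]. This version follows from the $k$-OV Hypothesis (Proposition 4). It also follows from their NC-SETH, and from the $2^{n-o(n)}$-hardness of satisfiability for formulas of size $2^{o(n)}$, because such circuits and formulas convert to branching programs of size $2^{o(n)}$.

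In *All-Nodes $\ell$-Cycle*, the input is a digraph with parts $V_1,\dots,V_\ell$, whose edges go from each part to the cyclically next one. The question is whether every vertex of $V_1$ lies on an $\ell$-cycle.

**All-Nodes Cycle Hypothesis** [ADLV23]. There is no $\eta>0$ such that, for all $\ell\ge3$, All-Nodes $\ell$-Cycle on sparse graphs of size $M$ can be solved in time $O(M^{2-\eta})$.

We know of no refutation of any of these three hypotheses.

### 1.3 New results

**Theorem 1.** Assume the BP Hypothesis or the $k$-OV Hypothesis. Distinguishing diameter at most 2 from diameter at least 4, in digraphs with weights in $\{0,1,2\}$, requires time $m^{46/43-o(1)}$. For every $\delta>0$, the same bound holds for $(2-\delta)$-approximation in digraphs with positive, polynomially bounded integer weights.

**Theorem 2.** Assume the All-Nodes Cycle Hypothesis. For every $\delta>0$, a $(2-\delta)$-approximation of the diameter of an unweighted digraph requires time $m^{6/5-o(1)}$, even if a constant additive error is allowed.

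**Theorem 3.** Assume the BP Hypothesis. Then (★) holds for unweighted digraphs.

At ratio $2-1/k-\delta$, the bounds compare as follows.

| Result | Digraphs | Hypothesis | Exponent | Gain |
|---|---|---|---|---|
| (★) | unweighted | $k$-OV | $1+\frac1{k-1}$ | |
| Theorem 1 | weighted | BP (weaker) | $1+\frac3{43}$ | larger exponent for all $k\ge16$ |
| Theorem 2 | unweighted | All-Nodes Cycle | $1+\frac15$ | larger exponent for all $k\ge7$ |
| Theorem 3 | unweighted | BP (weaker) | $1+\frac1{k-1}$ | weaker hypothesis |

Theorem 2 conditionally answers the question of [ADLV23]. For example, ratio $63/32$ with constant additive error takes time $\tilde O(m^{7/6})$ in unweighted undirected graphs [CGR16], but requires $m^{6/5-o(1)}$ in unweighted digraphs.

**Scope.** Theorem 1 uses weights, and Theorem 2 uses a different hypothesis. There is a known obstacle to avoiding both. Li [Li21] gave nondeterministic and co-nondeterministic algorithms that essentially match (★) in unweighted digraphs. A deterministic reduction proving an unweighted Theorem 1 would therefore give a new nondeterministic algorithm for branching-program unsatisfiability. We do not claim that our exponents are optimal, and we prove nothing new for undirected graphs.

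### 1.4 Ideas and credit

Section 3 converts labelled reachability instances into diameter instances. Its return edges play the role of the back edges of [DW21]. Section 4 obtains a gap of 2 from labels with only two nontrivial levels, by testing one predicate in three different ways. This is why the exponent does not decay. Sections 5–7 supply the tests.

The recurring tool is strict convexity, as in Behrend's construction [Beh46]. The midpoint argument of Section 4 is the one behind dense Ruzsa–Szemerédi graphs [RS78, AMS12]. The long unique paths of Section 6 come from shortcut lower bounds: Hesse's graphs [Hes03] and the improved alternation product of Lu, Vassilevska Williams, Wein and Xu [LVWX22]. We make such paths execute a program that repeatedly reads an input that no vertex stores. The tuple layout of Section 7 comes from [BRSVW18].

## 2. Preliminaries

Write $[q]=\{0,\dots,q-1\}$, and let $\|\cdot\|$ be the Euclidean norm. The size $|G|$ of a graph counts its vertices and edges. The *depth* of a DAG is the largest number of edges on a path. A *gadget* is a DAG with designated input and output vertices.

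All reductions are deterministic. Every graph below can be built within its stated size bound, up to polylogarithmic factors, which we suppress. The theorems extend to randomized algorithms by the usual repetition, if the hypotheses are assumed for randomized algorithms. When we assume a running time $O(m^{c-\varepsilon})$, we take $\varepsilon$ small enough that $c-\varepsilon\ge1$.

By convention, a branching program that has reached a sink stays there. A program of size $Z$ is therefore at a sink after $Z$ steps. Fixing variables does not increase its size.

**Proposition 4.** The $k$-OV Hypothesis (for all $k$, as stated above) implies the BP Hypothesis.

*Proof.* Suppose the BP Hypothesis fails for some $\eta$. We may assume $\eta\le1/2$. Fix $k>2/\eta$, and take a $k$-OV instance with $N$ vectors of dimension $d=O(\log N)$. By repeating vectors, assume $N$ is a power of two.

Consider a program whose $n=k\log_2N$ variables encode $k$ indices. For each coordinate, it looks up the $k$ entries in turn, each with a decision tree of $N-1$ nodes. It moves to the next coordinate on seeing a zero and rejects on seeing $k$ ones. It accepts after the last coordinate. For large $N$ its size is $O(kdN)\le N^2\le2^{\eta n}$. So $k$-OV can be solved in time $O(N^{(1-\eta)k})$. ∎

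## 3. From reachability to diameter

Fix integer constants $1\le H\le D$. Let $\mathcal S$ and $\mathcal T$ be disjoint rooted trees of height $H$. Each root has *level* $H$, and each child has level one less than its parent. Write $x\preceq_\lambda x'$ if $x'$ is an ancestor of $x$ at most $\lambda$ levels above it. Every node counts as its own ancestor.

A **$(D,H)$-network** is a DAG $\Gamma$ with weights in $\{0,\dots,D\}$ whose vertices include the nodes of both trees. The tree edges are not edges of $\Gamma$. Each vertex $c$ has labels $\sigma(c)\in\mathcal S$ and $\tau(c)\in\mathcal T$, and three conditions hold.

- **(N1)** No edge enters $\mathcal S$ or leaves $\mathcal T$. Each $s\in\mathcal S$ has labels $(s,\mathrm{root})$, and each $t\in\mathcal T$ has labels $(\mathrm{root},t)$.
- **(N2)** Every edge $c\to c'$ of weight $\lambda$ satisfies $\sigma(c)\preceq_\lambda\sigma(c')$ and $\tau(c')\preceq_\lambda\tau(c)$.
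- **(N3)** Every path from $\mathcal S$ to $\mathcal T$ has weight exactly $D$.

A pair $(s,t)\in\mathcal S\times\mathcal T$ is *low* if its levels sum to less than $H$. It is *connected* if $s$ reaches $t$ in $\Gamma$.

The network is **full** if every low pair is connected. It is **blocked** if there are level-0 nodes $s^*\in\mathcal S$ and $t^*\in\mathcal T$ such that no low pair consisting of an ancestor of $s^*$ and an ancestor of $t^*$ is connected.

**Lemma 5.** Given a $(D,H)$-network $\Gamma$ of depth at most $\Lambda$, where $\Lambda\ge2$, one can construct the following strongly connected digraphs.

(a) A graph of size $O(|\Gamma|)$ with weights in $\{0,\dots,D\}$. Its diameter is at most $D$ if $\Gamma$ is full, and at least $D+H$ if $\Gamma$ is blocked.

(b) For any integer $W\ge1$, an unweighted graph of size $O(W|\Gamma|)$. Its diameter is at most $DW+2\Lambda+2$ if $\Gamma$ is full, and at least $(D+H)W$ if $\Gamma$ is blocked.

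(c) For any integer $W\ge1$, a graph of size $O(|\Gamma|)$ with weights in $\{1,\dots,DW+1\}$ and the same diameter guarantees as in (b).

*Proof.* We first connect all pairs that are not low. For each pair of levels $(i,j)$ with $i+j\ge H$, add a hub vertex labelled by the two roots. Give it an edge of weight $H-i$ from every level-$i$ node of $\mathcal S$. Give it an edge of weight $D-H+i$ to every level-$j$ node of $\mathcal T$. Since $D-H+i\ge H-j$, conditions (N1)–(N3) still hold. Connectivity of low pairs is unchanged. Call the result $\Gamma^+$.

**(a)** For every vertex $c$ of $\Gamma^+$, add the *return edges* $c\to\sigma(c)$ and $\tau(c)\to c$ with weight 0, omitting loops. The graph is strongly connected, because
$$c\to\sigma(c)\leadsto\mathrm{root}(\mathcal T)\to\mathrm{root}(\mathcal S)\leadsto\tau(c')\to c'.$$
If $\Gamma$ is full, any two vertices are joined by a walk
$$c\to\sigma(c)\leadsto\tau(c')\to c' \tag{1}$$
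of weight $D$ with at most $\Lambda+2$ edges.

Now suppose $\Gamma$ is blocked and some path from $s^*$ to $t^*$ has weight less than $D+H$. Let $t$ be its first vertex in $\mathcal T$, and let $s$ be its last vertex in $\mathcal S$ before $t$. Every return edge enters $\mathcal S$ or leaves $\mathcal T$. So the segment from $s$ to $t$ lies in $\Gamma^+$ and has weight $D$. The prefix up to $s$ and the suffix from $t$ therefore have weights $\lambda_1,\lambda_2$ with $\lambda_1+\lambda_2<H$.

The prefix avoids $\mathcal T$. It uses only edges of $\Gamma^+$ and return edges $c\to\sigma(c)$, and the latter preserve $\sigma$. By (N2), $s^*\preceq_{\lambda_1}s$.

The suffix avoids $\mathcal S$, since otherwise it would contain a second segment of weight $D\ge H$. The symmetric argument gives $t^*\preceq_{\lambda_2}t$. Thus $(s,t)$ is a connected low pair of ancestors, a contradiction.

**(b)** Replace each edge $c\to c'$ of $\Gamma^+$ of weight $\lambda$ by a path of $\lambda W+2$ edges. Label its interior vertices $(\sigma(c),\tau(c'))$. Then add return edges for all vertices, old and new. Strong connectivity and the upper bound follow from the same walks as in (a).

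Suppose $\Gamma$ is blocked and some path from $s^*$ to $t^*$ has length less than $(D+H)W$. Define $s,t$ as before. The segment between them is a subdivided path of $\Gamma^+$, of length at least $DW$. The prefix and suffix have lengths $\lambda_1,\lambda_2$ with $\lambda_1+\lambda_2<HW$. Again the prefix avoids $\mathcal T$ and the suffix avoids $\mathcal S$.

Since the prefix avoids $\mathcal T$, it can enter a subdivided edge only from its tail. Along the prefix, $\sigma$ changes only on the last edge of a subdivided edge. By (N2), a rise of $\lambda$ levels therefore requires a complete traversal of at least $\lambda W$ edges. Hence $s^*\preceq_{\lambda_1/W}s$.

Symmetrically, the suffix can leave a subdivided edge only at its head, and $\tau$ changes only on first edges. Hence $t^*\preceq_{\lambda_2/W}t$, giving the same contradiction.

**(c)** In the graph from (a), replace each weight $\lambda$ by $\lambda W+1$. The upper bound follows from (1), and the lower bound from (a). ∎

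**Corollary 6.** Fix $1\le\alpha<(D+H)/D$. One call to an $\alpha$-approximation algorithm, even with a constant additive error $C$, distinguishes full networks from blocked ones. The call can be made on an unweighted digraph of size $O(\Lambda|\Gamma|)$. Alternatively, it can be made on a digraph of size $O(|\Gamma|)$ with positive integer weights $O(\Lambda)$.

*Proof.* Apply (b) or (c) with $W=O(\Lambda)$ large enough that $\big((D+H)/\alpha-D\big)W>2\Lambda+2+C$. ∎

Each reduction below produces a family of networks. For one answer to the original problem, all of them are full. For the other answer, at least one is blocked. One diameter call per network therefore decides the problem.

## 4. A network with gap 2

Let $Y=[P]^e$, where $e$ is a constant, and let $X$ be a finite nonempty set.

A **tester** for $\phi:Y\times X\to\{0,1\}$ is a gadget with inputs indexed by $Y\times X$ and outputs indexed by $Y$, such that
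$$\text{input }(y,x)\text{ reaches output }y\iff\phi(y,x)=1.$$
Nothing is required about paths from $(y,x)$ to other outputs.

Let $Q:Y^3\times X\to\{0,1\}$, and let $\ominus$ denote coordinatewise subtraction modulo $P$. The **slices** of $Q$ are the following functions, for $a,b\in Y$ and $z\in[2P]^e$:
$$
\begin{aligned}
\phi^0_{a,b}(y,x)&=Q(a,b,y,x),\\
\phi^1_{a,z}(y,x)&=Q(a,z\ominus y,y,x),\\
\phi^2_{z,b}(y,x)&=Q(z\ominus y,b,y,x).
\end{aligned}
$$

**Lemma 7.** Suppose we are given, for every slice of $Q$, a tester of size at most $\Sigma$ and depth at most $\Lambda$. Then we can construct $O(P^4)$ networks with $D=H=2$, each of size $O\big(|Y|^2(\Sigma+|Y|^2)\big)$ and depth $\Lambda+O(1)$. If $Q\equiv1$, all of them are full. Otherwise, at least one is blocked.

*Proof.* We build one network for each $(\mu_1,\mu_2)\in[eP^2]^2$.

The root of $\mathcal S$ has children $s_a$ for $a\in Y$. Each $s_a$ has children $s_{a,y,x}$ for $(y,x)\in Y\times X$. The tree $\mathcal T$ has nodes $t_b$ and $t_{b,y,x}$ arranged in the same way.

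Call $y\in Y$ *$\mu$-compatible with $z$* if $z-y\in Y$ and $\|z-2y\|^2=\mu$, with arithmetic over the integers.

The network has three parts, one for each low pair of levels. Edges inside testers have weight 0.

**Part 0, for levels $(0,0)$.** For each $(a,b)$, take a tester for $\phi^0_{a,b}$ and fresh vertices $o_y,o'_y$ for $y\in Y$. Label all these vertices $(s_a,t_b)$. For all $y,x$, add:

- weight-1 edges from $s_{a,y,x}$ to input $(y,x)$ and to $o_y$;
- weight-0 edges from output $y$ to $o'_y$, and from $o_y$ to every $o'_{y'}$ with $y'\ne y$;
- a weight-1 edge from $o'_y$ to $t_{b,y,x}$.

**Part 1, for levels $(0,1)$.** For each $(a,z)$, take a tester for $\phi^1_{a,z}$ and label its vertices $(s_a,\mathrm{root})$. For each $y$ that is $\mu_1$-compatible with $z$, add weight-1 edges from $s_{a,y,x}$ to input $(y,x)$ for all $x$, and from output $y$ to $t_{z-y}$.

Also add a direct edge $s_{a,y,x}\to t_b$ of weight 2 whenever $\|y-b\|^2\ne\mu_1$.

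**Part 2, for levels $(1,0)$.** This is the mirror image of Part 1. For each $(z,b)$, take a tester for $\phi^2_{z,b}$, reverse its edges, and label its vertices $(\mathrm{root},t_b)$. For each $y$ that is $\mu_2$-compatible with $z$, add weight-1 edges from $s_{z-y}$ to the former output $y$, and from the former input $(y,x)$ to $t_{b,y,x}$ for all $x$.

Also add a direct edge $s_a\to t_{b,y,x}$ of weight 2 whenever $\|y-a\|^2\ne\mu_2$.

Weight-0 edges preserve both labels. Every other edge moves each label in the direction required by (N2), by at most its weight. Each path from $\mathcal S$ to $\mathcal T$ is a direct edge or has exactly two weight-1 edges. So (N1)–(N3) hold.

There are $O(|Y|^2)$ testers and $O(|Y|^3|X|)$ direct edges. Since $\Sigma\ge|Y||X|$, the size bound follows. It remains to determine which low pairs are connected.

*Levels $(0,0)$.* If $y\ne y'$, then $s_{a,y,x}$ reaches $t_{b,y',x'}$ through $o_y$. If $y=y'$, a path must cross the tester for $\phi^0_{a,b}$ from input $(y,x)$ to output $y$. Such a path exists exactly when $Q(a,b,y,x)=1$.

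*Levels $(0,1)$.* If $\|y-b\|^2\ne\mu_1$, then $s_{a,y,x}$ reaches $t_b$ directly. Suppose $\|y-b\|^2=\mu_1$. A path must cross a tester for some $\phi^1_{a,z}$ from input $(y,x)$ to output $y'=z-b$. Compatibility of $y$ and $y'$ gives
$$\|z-2y\|^2=\mu_1,\qquad\|z-2b\|^2=\|z-2y'\|^2=\mu_1.$$
Apply the parallelogram law to $z-2y$ and $z-2b$:
$$4\|z-y-b\|^2+4\|y-b\|^2=4\mu_1.$$
Hence $z=y+b$ and $y'=y$. Conversely, $y$ is $\mu_1$-compatible with $y+b$. So the pair is connected exactly when $\phi^1_{a,y+b}(y,x)=Q(a,b,y,x)=1$.

*Levels $(1,0)$.* By symmetry, $s_a$ reaches $t_{b,y,x}$ exactly when $\|y-a\|^2\ne\mu_2$ or $Q(a,b,y,x)=1$.

If $Q\equiv1$, every network is therefore full. If $Q(a,b,y,x)=0$, take $\mu_1=\|y-b\|^2$ and $\mu_2=\|y-a\|^2$. That network is blocked by $s^*=s_{a,y,x}$ and $t^*=t_{b,y,x}$. ∎

## 5. Unweighted digraphs: proof of Theorem 2

Suppose a $(2-\delta)$-approximation, possibly with constant additive error, runs in time $O(m^{6/5-\varepsilon})$. Take an All-Nodes $\ell$-Cycle instance of size $M$, with $V_1$ nonempty.

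Add a copy $u'$ of each $u\in V_1$, and redirect the edges leaving $V_\ell$ to these copies. This gives a DAG $B$ of size $O(M)$ and depth at most $\ell$. A vertex $u\in V_1$ lies on an $\ell$-cycle exactly when it reaches $u'$ in $B$.

Set $e=\lceil2/\varepsilon\rceil$, $P=\lceil M^{1/(3e)}\rceil$ and $Y=[P]^e$. Then $|Y|=O(M^{1/3})$ and $|Y|^3\ge M$. Fix a surjection $\pi:Y^3\to V_1$. Let $X$ be a singleton, which we omit from the notation. Define $Q(a,b,y)=1$ exactly when $\pi(a,b,y)$ lies on an $\ell$-cycle. The instance is positive exactly when $Q\equiv1$.

Every slice asks, on argument $y$, whether an explicitly known vertex $u_y$ lies on an $\ell$-cycle. For its tester, take one copy of $B$. Add edges from input $y$ to $u_y$, and from $u'_y$ to output $y$. This tester has size $O(M)$ and depth at most $\ell+2$.

Lemma 7 gives $O(P^4)$ networks of size $O(M^{5/3})$ and depth $O(\ell)$. Corollary 6 turns each into an unweighted digraph of size $O(\ell M^{5/3})$. The total time is
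$$O\big(P^4(\ell M^{5/3})^{6/5-\varepsilon}\big)\le O\big(\ell^2M^{\,2-5\varepsilon/3+4/(3e)}\big)\le O(\ell^2M^{2-\varepsilon}).$$
The saving in the exponent does not depend on $\ell$. This contradicts the All-Nodes Cycle Hypothesis. ∎

## 6. Weighted digraphs: proof of Theorem 1

We build a tester of size about $R^{25}$ that performs $R^3$ program evaluations for each of its $R^{25}$ inputs. It never stores a certain part $v$ of its input. Instead it guesses $v$ again at every program step, one coordinate at a time. A single identity at the end certifies that all guesses were correct.

**Lemma 8.** Let $R=2^\nu$ with $\nu$ sufficiently large. Identify $Y$ with $\{0,1\}^{9\nu}$, and let $X=[R^4]^4$. Suppose $F:Y\times X\times[R^3]\to\{0,1\}$ is computed by a given branching program of size $Z$, with integers written in binary. Then
$$\phi(y,x)=\bigwedge_{h\in[R^3]}F(y,x,h)$$
has a tester of size at most $R^{25}Z^7\,2^{O(\sqrt\nu)}$ and depth $O(ZR^3)$.

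*Proof.* **Encoding.** Write $y=(v,\theta)$ with $v\in[R]^4$ and $\theta\in\{0,1\}^{5\nu}$. Put $\beta=\lceil\sqrt\nu\rceil$ and $J=\lceil5\nu/\beta\rceil$. Split $\theta$ into blocks $\theta_1,\dots,\theta_J\in[2^\beta]$.

Choose distinct primes $p_1,\dots,p_J$ between $2^\beta$ and $2^{\beta+1}$. They exist for large $\nu$ by the prime number theorem. Their product satisfies
$$\Pi:=\prod_jp_j\le2^{(\beta+1)J}\le R^5\,2^{O(\sqrt\nu)}.$$
Let $\hat\theta\in[\Pi]$ be the integer with $\hat\theta\bmod p_j=\theta_j$ for every $j$.

**Vertices.** Let $K=ZR^3$. Apart from inputs and outputs, a vertex is a configuration consisting of:

- a round number $r\in\{0,\dots,K\}$ and a phase in $\{1,2,3,4\}$;
- registers $\xi\in[2ZR^4]^4$ and $q\in[\Pi+12ZR^5]$;
- a program node $g$ and a scratch value $\kappa\in[2^{\beta+1}]$.

Edges that would leave these ranges are omitted.

**Input edges.** Input $(v,\theta,x)$ has one edge. It leads to round 0, phase 1, with $g$ the start node, $\kappa=0$, and
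$$\xi=x,\qquad q=\hat\theta+2\langle v,x\rangle.$$

**Rounds.** Each round $r<K$ consists of four edges. The $i$-th edge chooses any $u_i\in[R]$, adds $u_i$ to $\xi_i$, and adds $u_i^2$ to $q$. The value $u_i$ is not otherwise stored.

The round also advances the program by one step. Let $\xi,q$ denote the register values at the start of the round. The query at $g$ is answered using the *claimed values*
$$
\tilde v_i=u_i,\qquad \tilde x_i=(\xi_i-ru_i)\bmod R^4,\qquad \tilde h=\lfloor r/Z\rfloor,
$$
$$
\tilde\theta_j=\Big(q-\sum_{i=1}^4(2u_i\xi_i-ru_i^2)\Big)\bmod p_j.
$$
Only one bit is queried, so the scratch value suffices to compute the answer:

- A bit of $\tilde v_i$ or $\tilde x_i$ is known on the $i$-th edge, which stores it in $\kappa$.
- A bit of $\tilde h$ is determined by $r$.
- For a bit of $\tilde\theta_j$, the first edge initializes $\kappa$ to $q\bmod p_j$. For $i=1,\dots,4$, the $i$-th edge then subtracts $2u_i\xi_i-ru_i^2$ modulo $p_j$.

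The fourth edge updates $g$, clears $\kappa$ and increments the round number. If $Z$ divides $r+1$, this edge exists only when the updated node is the accepting sink, and it then resets $g$ to the start node.

On any path from an input, $\xi_i<R^4+KR\le2ZR^4$ and $q<\Pi+8R^5+4KR^2\le\Pi+12ZR^5$. So the range restrictions never cut such a path.

**Output edges.** A configuration with $r=K$, phase 1, $\kappa=0$ and $g$ the start node has an edge to output $(v,\theta)$ exactly when
$$q-2\langle v,\xi\rangle+K\|v\|^2=\hat\theta.\tag{2}$$

**Correctness.** Consider a path from input $(v,\theta,x)$ through all $K$ rounds. Let $u^{(r)}\in[R]^4$ be its choices in round $r$. Its final registers are
$$\xi=x+\sum_ru^{(r)},\qquad q=\hat\theta+2\langle v,x\rangle+\sum_r\|u^{(r)}\|^2.$$
For the output with the same index $(v,\theta)$, the left side of (2) equals
$$\hat\theta+\sum_r\|u^{(r)}-v\|^2.$$
So the path continues to that output exactly when $u^{(r)}=v$ in every round.

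With these choices, round $r$ starts with $\xi=x+rv$ and $q=\hat\theta+2\langle v,x\rangle+r\|v\|^2$. Substitution gives $\tilde v=v$, $\tilde x=x$ and $\tilde\theta_j=\theta_j$. The $h$-th group of $Z$ rounds therefore evaluates $F(y,x,h)$ correctly. It can be completed exactly when this value is 1. Thus input $(y,x)$ reaches output $y$ exactly when $\phi(y,x)=1$.

**Size.** The number of configurations is at most
$$O(ZR^3)\cdot(2ZR^4)^4\cdot ZR^5\,2^{O(\sqrt\nu)}\cdot Z\cdot2^{\beta+1}\le R^{24}Z^7\,2^{O(\sqrt\nu)}.$$
Each has at most $R$ edges to other configurations. There are $R^{25}$ input edges. For each of the $R^9$ outputs and each $\xi$, equation (2) determines $q$. So there are $O(R^{25}Z^4)$ output edges, and they can be listed directly. The depth is at most $4K+2$. ∎

**Proof of Theorem 1.** By Proposition 4, it suffices to assume the BP Hypothesis. Suppose either problem in the theorem can be solved in time $O(m^{46/43-\varepsilon})$. Put $e=\lceil4/\varepsilon\rceil$.

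Take a branching program of size $Z$ on $n$ variables. Swap its sinks, and let $f$ be the resulting function. We must decide whether $f\equiv1$.

After adding $O(1)$ unused variables, we have $n=46\nu$ with $e\mid\nu$. Set $R=2^\nu$, $P=R^{9/e}$, $Y=[P]^e$ and $X=[R^4]^4$. Split the variables into $(a,b,y,x,h)$, with $9\nu,9\nu,9\nu,16\nu,3\nu$ bits respectively. Define
$$Q(a,b,y,x)=\bigwedge_{h\in[R^3]}f(a,b,y,x,h).$$
Then $Q\equiv1$ exactly when $f\equiv1$.

For fixed $z$, a bit of $z\ominus y$ depends on one base-$P$ digit of $y$. A query to it can be replaced by a decision tree with $P-1$ nodes. So every slice of $Q$ has the form required by Lemma 8, with a program of size at most $PZ$.

Since $|Y|^2=R^{18}$, Lemmas 7 and 8 give $O(P^4)$ networks, each of size at most
$$R^{43}(PZ)^7\,2^{O(\sqrt\nu)}.$$
For the 2-versus-4 problem, apply Lemma 5(a). For positive weights, apply the weighted case of Corollary 6; the weights are $O(PZR^3)$ and hence polynomially bounded. In both cases the size grows by only a constant factor.

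Since $46/43<2$, the total time is at most
$$R^{46-43\varepsilon}P^{18}Z^{14}\,2^{O(\sqrt\nu)}.$$
We have $P^{18}=R^{162/e}\le R^{41\varepsilon}$, so this is at most $2^{(1-\varepsilon/23)n+o(n)}Z^{14}$. For a sufficiently small $\eta>0$ and all $Z\le2^{\eta n}$, the time is $O(2^{(1-\eta)n})$. This contradicts the BP Hypothesis. ∎

## 7. The original trade-off from branching programs

Earlier reductions check one coordinate of a $k$-OV instance along a path. The next gadget evaluates an arbitrary branching program instead.

**Lemma 9.** Let $d$ be a constant, $R$ a power of two, $X=[R]^d$ and $\mu\in[dR^2]$. Suppose $F:X^2\to\{0,1\}$ is computed by a given branching program of size $Z$. There is a gadget of size $O(R^{d+4}Z^{d+3})$ and depth $O(Z)$, with inputs and outputs indexed by $X$, such that
$$x\text{ reaches }y\iff F(x,y)=1\ \text{ or }\ \|x-y\|^2\ne\mu.$$

*Proof.* The gadget has two parts that share only the inputs and outputs.

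**Bypass.** Its vertices are $(i,z,q)$ with $0\le i\le d$, $z\in X$ and $q\in[dR^2]$. Input $x$ leads to $(0,x,0)$. An edge from layer $i-1$ to layer $i$ chooses $\bar y\in[R]$, adds $(\bar y-z_i)^2$ to $q$, and replaces $z_i$ by $\bar y$. Vertex $(d,y,q)$ leads to output $y$ when $q\ne\mu$. This part connects exactly the pairs with $\|x-y\|^2\ne\mu$.

**Simulation.** A vertex consists of a layer in $\{0,\dots,dZ\}$, registers $z\in[ZR]^d$ and $q\in[dZR^2]$, and a program node $g$. Input $x$ leads to layer 0 with $z=Zx$, $q=0$ and $g$ the start node.

The steps between layers form rounds $r=0,\dots,Z-1$, each with steps $i=1,\dots,d$. Step $(r,i)$ chooses $\bar x,\bar y\in[R]$ satisfying
$$z_i=(Z-r)\bar x+r\bar y.\tag{3}$$
With $u_{r,i}=\bar y-\bar x$, it adds $u_{r,i}$ to $z_i$ and $u_{r,i}^2$ to $q$. If $g$ queries a bit of $x_i$ or $y_i$, the step advances $g$ using $\bar x$ or $\bar y$ respectively. Otherwise $g$ is unchanged.

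The last-layer vertex with $z=Zy$, $q=Z\mu$ and $g$ accepting leads to output $y$.

In both parts, out-of-range edges are omitted; paths from inputs always stay in range. There are $O(R^{d+2}Z^{d+3})$ vertices, each of out-degree $O(R^2)$.

It remains to consider pairs with $\|x-y\|^2=\mu$. Any simulation path from $x$ to $y$ satisfies $\sum_ru_{r,i}=Z(y_i-x_i)$ for every $i$, and $\sum_{r,i}u_{r,i}^2=Z\mu$. Therefore
$$\sum_{r,i}\big(u_{r,i}-(y_i-x_i)\big)^2=Z\mu-2Z\mu+Z\mu=0.$$
So $u_{r,i}=y_i-x_i$ at every step, and $z_i=Zx_i+r(y_i-x_i)$ just before step $(r,i)$. Equation (3) then forces $\bar x=x_i$ and $\bar y=y_i$. The path follows the true computation and ends at the accepting sink, so $F(x,y)=1$.

Conversely, the true digits always satisfy (3). Each round then advances the program at least once until it reaches a sink. If $F(x,y)=1$, these choices give a path to output $y$. ∎

**Proof of Theorem 3.** Suppose a $(2-1/k-\delta)$-approximation runs in time $O(m^{k/(k-1)-\varepsilon})$. Put $d=\lceil(4k+12)/\varepsilon\rceil$.

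As before, we must decide whether a program $f$ of size $Z$ on $n$ variables is identically 1. Pad so that $kd\mid n$. Set $R=2^{n/(kd)}$, $X=[R]^d$ and $N=|X|=2^{n/k}$. View $f$ as a function on $X^k$.

For each $(\mu_1,\dots,\mu_{k-1})\in[dR^2]^{k-1}$ we build a network with $D=k$ and $H=k-1$. Each tree is a copy of the set of tuples over $X$ of length at most $k-1$, rooted at the empty tuple. In $\mathcal S$, the parent of a tuple deletes its last entry. In $\mathcal T$, it deletes the first entry. A tuple of length $j$ has level $k-1-j$.

For $1\le p\le k-1$, $u\in X^{p-1}$ and $v\in X^{k-p-1}$, let $C_p(u,v)$ be the gadget of Lemma 9 for $(x,y)\mapsto f(u,x,y,v)$ and $\mu_p$. Give its edges weight 0, and label its vertices $(u,v)$. Add the following edges:

1. from $(u,x)\in\mathcal S$ to input $x$ of $C_p(u,v)$, with weight $k-p$;
2. from output $y$ of $C_p(u,v)$ to $(y,v)\in\mathcal T$, with weight $p$;
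3. if $p\ge2$ and $u=(u',x')$, from output $y$ of $C_p(u,v)$ to input $x'$ of $C_{p-1}(u',(y,v))$, with weight 1.

Condition (N1) is immediate. The three edge types move $(\sigma,\tau)$ by $(1,k-p-1)$, $(p-1,1)$ and $(1,1)$ levels, in the required directions. This gives (N2). A path that enters at stage $p$ and leaves at stage $p'\le p$ has weight $(k-p)+(p-p')+p'=k$. This gives (N3).

The low pairs are exactly the pairs
$$s=(a_1,\dots,a_p),\qquad t=(b_{p'+1},\dots,b_k),\qquad1\le p'\le p\le k-1.$$

If $f\equiv1$, each gadget connects all its inputs to all its outputs. For $j=p,p-1,\dots,p'$, cross $C_j\big((a_1,\dots,a_{j-1}),(b_{j+2},\dots,b_k)\big)$ from $a_j$ to $b_{j+1}$. This connects $s$ to $t$, so every network is full.

Suppose instead that $f(w_1,\dots,w_k)=0$. Take $\mu_p=\|w_p-w_{p+1}\|^2$ for all $p$. Let $s^*=(w_1,\dots,w_{k-1})$ and $t^*=(w_2,\dots,w_k)$. Suppose a path joins a low pair of their ancestors, and that its first gadget $C_p(u,v)$ is crossed from $x$ to $y$. Then $(u,x)=(w_1,\dots,w_p)$. Later stages only prepend entries to $(y,v)$, so $(y,v)$ is a suffix of the path's endpoint and equals $(w_{p+1},\dots,w_k)$. Lemma 9 rules out this crossing. So this network is blocked.

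There are $O(R^{2k-2})$ networks, each of size $O(N^{k-1}R^4Z^{d+3})$ and depth $O(Z)$. Since $(D+H)/D=2-1/k$, Corollary 6 applies and gives unweighted digraphs of size $O(N^{k-1}R^4Z^{d+4})$. Using $k/(k-1)\le2$ and $R=N^{1/d}$, the total time is
$$O\big(N^{k-(k-1)\varepsilon}R^{2k+6}Z^{2d+8}\big)\le O\big(2^{(1-\varepsilon/(2k))n}Z^{2d+8}\big).$$
For a sufficiently small $\eta>0$ and all $Z\le2^{\eta n}$, this is $O(2^{(1-\eta)n})$. This contradicts the BP Hypothesis. ∎
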